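\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb}

\let\leq\leqslant
\let\geq\geqslant
\let\wt\widetilde
\let\ov\overline
\let\moins\smallsetminus
\def\CC{\mathbb{C}}
\def\NN{\mathbb{N}}
\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cO{\mathcal{O}}
\def\ax{\mathrm{ax}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\begin{document}
\title[Real hypersurfaces of odd dimension]{The number of components of a real hypersurface of odd dimension}
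\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Harnack's bound for the number of connected components, extended to real hypersurfaces by the Smith inequality, is not asymptotically sharp in any odd dimension at least three. For degree $d$ in $\PP^n$, $n$ even, the bound $d^n/2$ is replaced with $c_nd^n+O(d^{n-1})$, where $c_4=15/32$ and $c_n$ tends to $1/4$. The same constants work in every real projective manifold. They come from an odd-dimensional analogue of the Petrovsky-Oleinik inequality.
\end{abstract}

\maketitle

\section*{Introduction}
By Harnack's theorem, a smooth real plane curve of genus $g$ has at most $g+1$ connected components, and this number is reached in every degree. For a smooth real hypersurface $X$ of degree $d$ in $\PP^n$, $n\geq2$, the Smith inequality and Poincar\'e duality give the similar bound
\[
b_0(\RR X)\leq\tfrac12\,b_*(\CC X)=\tfrac12\,d^n+O(d^{n-1}).
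\]
Bihan \cite{Bihan} has proved that the largest value of $b_0(\RR X)$ is equivalent to $\zeta_{0,n}d^n$ for some constant $\zeta_{0,n}$. Thus $\zeta_{0,2}=1/2$ and $\zeta_{0,n}\leq1/2$. The determination of these constants belongs to the first part of Hilbert's sixteenth problem.

When $X$ has even dimension, the inequality of Petrovsky and Oleinik \cite{P-O}, in the form given to it by Kharlamov \cite{Kharlamov}, bounds $\chi(\RR X)$ by the middle Hodge number. It implies $\zeta_{0,n}<1/2$, for instance $\zeta_{0,3}\leq5/12$. When $X$ has odd dimension, $\chi(\RR X)$ vanishes and, as far as we know, $1/2$ has remained the best upper bound (see \cite{D-K,Bihan,Arnal} for the state of the problem). Better bounds have been obtained for hypersurfaces produced by special kinds of combinatorial patchworking \cite{R-S,Demory}.

In this article, we prove that the value $1/2$ is not reached in any odd dimension at least three. Let us write $n=2m+2$ with $m\geq1$, let $r=n-1$, and let us set
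\[
v_n=\vol\{t\in[0,1]^n\mid t_1+\cdots+t_n\leq m\},\qquad c_n=\frac12-\frac{n-1}{2(n-2)}\,v_n.
\]
Our results are the following:
\begin{itemize}
\item
we have $b_0(\RR X)\leq c_nd^n+O(d^{n-1})$, with $c_4=15/32$, $c_6=259/576$ and $c_n=1/4+O(n^{-1/2})$;
\item
the weighted sum $\sum_i(-1)^i(r-2i)b_i(\RR X)$ is bounded by $2r\,h^{m,m+1}(\CC X)$, up to the Smith deficiency of $X$ and to terms of lower order;
\item
both bounds extend to hypersurfaces of large degree in any real projective manifold of dimension $n$.
\end{itemize}
We do not obtain the exact value of $\zeta_{0,n}$, and we do not claim that $c_n$ is optimal.

The use of the Euler-Jacobi formula in such questions is due to Petrovsky \cite{Petrovsky} and to Petrovsky and Oleinik \cite{P-O}. Its interpretation by means of an isotropic subspace of a quadratic form is found in the work of Arnold \cite{Arnold} and Khovanskii \cite{Khovanskii}. These forms have rank one at each critical point and only detect the parity of the Morse index. What we add is to let the Hessian \emph{matrix} act on vector-valued polynomials. The resulting form distinguishes the extrema from all the other critical points.

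Section \ref{sec:morse} introduces this form and explains how an isotropic subspace of it constrains the Betti numbers. In Section \ref{sec:proj} we construct such a subspace for hypersurfaces in $\PP^n$, and we deduce Theorems \ref{th:b0} and \ref{th:petrovsky}. The case of an arbitrary ambient manifold is treated in Section \ref{sec:general}.

\section{Hessians and Morse numbers}\label{sec:morse}
Throughout the article, $n=2m+2$ and $r=2m+1$, with $m\geq1$. If $X$ is a variety defined over $\RR$, we denote by $\CC X$ and $\RR X$ its sets of complex and real points, and smoothness always refers to $\CC X$. Betti numbers are taken with coefficients in $\ZZ/2$, and $b_*$ is their sum. We will use the Smith inequality $b_*(\RR X)\leq b_*(\CC X)$ (see e.g.\ \cite{D-K}). The signature of a real symmetric matrix $M$ is denoted by $\sgn M$.

\subsection{Quadratic forms on a finite set}
Let $Z$ be a finite set equipped with an involution $p\mapsto\ov p$. We say that a function $\alpha:Z\to\CC$ is \emph{real} if $\alpha(\ov p)=\ov{\alpha(p)}$ for all $p$. Real functions form an $\RR$-vector space $\RR[Z]$ of dimension $|Z|$.

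\begin{lemma}\label{lem:iso}
Let $(M_p)_{p\in Z}$ be invertible complex symmetric matrices of size $r$ satisfying $M_{\ov p}=\ov{M_p}$. Let $W\subset\RR[Z]$ be a subspace of dimension $\iota$ such that
\[
\sum_{p\in Z}\alpha(p)\beta(p)M_p=0\qquad\text{for all }\alpha,\beta\in W.
\]
Then $\bigl|\sum_{p=\ov p}\sgn M_p\bigr|\leq r(|Z|-2\iota)$.
\end{lemma}

\begin{proof}
Let us consider on $\RR[Z]^r$ the real symmetric bilinear form
\[
(u,u')\longmapsto\sum_{p\in Z}{}^tu(p)\,M_p\,u'(p).
\]
It is an orthogonal sum indexed by the orbits of the involution. A fixed point $p$ contributes the real matrix $M_p$. A pair $\{p,\ov p\}$ contributes the quadratic form $2\operatorname{Re}({}^tuM_pu)$ on $\CC^r$. The latter is nondegenerate, and has signature zero because multiplication by $\sqrt{-1}$ changes its sign. The total form is thus nondegenerate, of rank $r|Z|$ and of signature $\sum_{p=\ov p}\sgn M_p$. By assumption the subspace $W^r$ is isotropic, so both indices of inertia are at least $r\iota$.
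\end{proof}

\subsection{The form attached to a critical point}\label{subsec:hessian}
Let $f$ be a holomorphic function of $y_1,\dots,y_n$ near a point $p$, with $f(p)=0$ and $df(p)\neq0$. We denote partial derivatives by subscripts and we set
\[
H=(f_{ij})_{1\leq i,j\leq r},\qquad J=\det\frac{\partial(f_1,\dots,f_r,f)}{\partial(y_1,\dots,y_n)}.
\]
The point $p$ is critical for the restriction of $y_n$ to $\{f=0\}$ if and only if $f_1(p)=\cdots=f_r(p)=0$.

\begin{lemma}\label{lem:hessian}
Such a critical point is nondegenerate if and only if $J(p)\neq0$. In this case, the symmetric matrix
\[
M_p=\frac{f_nH}{J}(p)
\]
is invertible. If moreover $f$ and $p$ are real and $p$ has Morse index $i$, then
\[
\sgn M_p=(-1)^i(r-2i).
\]
\end{lemma}

\begin{proof}
At $p$ we have $f_n\neq0$ and $J=f_n\det H$. The hypersurface is locally the graph of a function of $y_1,\dots,y_r$, whose Hessian at $p$ is $Q=-H/f_n$. This gives the first two assertions, together with
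\[
M_p=\frac{H}{\det H}=(-f_n)^{1-r}\,\frac{Q}{\det Q}.
\]
In the real case the factor $(-f_n)^{1-r}$ is positive, since $r$ is odd. Lastly, $\sgn Q=r-2i$ and $\det Q$ has sign $(-1)^i$.
\end{proof}

Let us notice that the weight $(-1)^i(r-2i)$ is equal to $r$ at a minimum \emph{and} at a maximum, and that it is at least $-(r-2)$ at any other critical point.

\subsection{From Morse numbers to Betti numbers}\label{subsec:pencil}
Let $X$ be a smooth projective variety of dimension $r$, embedded over $\RR$ in a projective space, and let $x_0,x_n$ be two real linear forms.

\begin{definition}
We say that the pair $(x_0,x_n)$ is \emph{admissible} if
\begin{enumerate}
\item
$X_\infty=X\cap\{x_0=0\}$ and $X_\ax=X\cap\{x_0=x_n=0\}$ are cut out transversally,
\item
all critical points of $h=x_n/x_0$ on $\CC X\moins\CC X_\infty$ are nondegenerate.
\end{enumerate}
\end{definition}

By the existence of Lefschetz pencils (see e.g.\ \cite{Lamotke}), these conditions hold on a nonempty Zariski open set of pairs, which contains real points. Given an admissible pair, we denote by $Z$ the finite set of complex critical points of $h$. Computing the Euler characteristic of the total space of the pencil gives the classical formula
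\begin{equation}\label{eq:class}
|Z|=(-1)^r\bigl(\chi(\CC X)-2\chi(\CC X_\infty)+\chi(\CC X_\ax)\bigr).
\end{equation}
Let $N_i$ be the number of real points of $Z$ having index $i$. We set
\[
\sigma=\sum_{i=0}^r(-1)^i(r-2i)N_i,\qquad
\chi'(\RR X)=\sum_{i=0}^r(-1)^i(r-2i)\,b_i(\RR X).
\]
As $\chi(\RR X)=0$, the number $\chi'(\RR X)$ is twice the secondary Euler characteristic $\sum_i(-1)^{i-1}i\,b_i$ considered in \cite{Ramachandran}, here with coefficients in $\ZZ/2$.

\begin{proposition}\label{prop:morse}
Let $\iota$ be a number such that $|\sigma|\leq r(|Z|-2\iota)$. Then
\begin{gather}
b_0(\RR X)\leq\frac{|Z|}2-\frac{r\iota}{2(r-1)}+b_0(\RR X_\infty),\label{eq:morse1}\\
|\chi'(\RR X)|+b_*(\RR X)\leq|Z|+r(|Z|-2\iota)+n^2\varepsilon,\label{eq:morse2}
\end{gather}
where $\varepsilon=2b_*(\RR X_\infty)+b_*(\RR X_\ax)$.
\end{proposition}

\begin{proof}
Let us set $E=N_0+N_r$. From the values of the weights we get
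\[
rE-(r-2)(|Z|-E)\leq\sigma\leq r(|Z|-2\iota),
\]
that is, $E\leq|Z|-r\iota/(r-1)$. A component of $\RR X$ which avoids $\RR X_\infty$ contains a minimum and a maximum of $h$, and at most $b_0(\RR X_\infty)$ components meet $\RR X_\infty$. This proves \eqref{eq:morse1}.

For \eqref{eq:morse2}, let us introduce
\[
T=\{(x,\theta)\in\RR X\times[-\pi/2,\pi/2]\mid x_n\cos\theta=x_0\sin\theta\}.
\]
By admissibility, $T$ is a compact manifold whose boundary consists of two copies $T_\pm=\{\theta=\pm\pi/2\}$ of $\RR X_\infty$. The function $\theta$ is a Morse function on $T$, without critical points on the boundary, and it has $N_i$ critical points of index $i$. Let $N(t)=\sum_iN_it^i$, and let $P(t)=\sum_iP_it^i$ be the Poincar\'e polynomial of the pair $(T,T_-)$. The Morse inequalities read
\[
N(t)=P(t)+(1+t)S(t),
\]
where $S$ has nonnegative coefficients. The linear form $s(G)=rG(-1)+2G'(-1)$ sends $t^i$ to $(-1)^i(r-2i)$, and sends $(1+t)S$ to $2S(-1)$. Therefore,
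\[
|s(P)|\leq|\sigma|+2S(1)=|\sigma|+N(1)-P(1)\leq r(|Z|-2\iota)+|Z|-P(1).
\]

It remains to compare $P_i=\dim H^i_c(T\moins T_-)$ with $b_i(\RR X)$. The manifold $\RR X\moins\RR X_\infty$ is open in $\RR X$. It is also open in $T\moins T_-$, where its complement is the union of $T_+$ and of $\RR X_\ax\times(-\pi/2,\pi/2)$. The exact sequences of cohomology with compact supports give $|P_i-b_i(\RR X)|\leq\varepsilon$ for all $i$. There are $n$ indices $i$, and $|r-2i|+1\leq n$ for each of them, hence \eqref{eq:morse2}.
\end{proof}

\section{Hypersurfaces in projective space}\label{sec:proj}
In this section, $X\subset\PP^n$ is a smooth real hypersurface of degree $d\geq2$, with equation $F(x_0,\dots,x_n)=0$. We choose real coordinates for which $(x_0,x_n)$ is admissible. The constants implied in the symbol $O(d^{n-1})$ only depend on $n$.

\subsection{An isotropic subspace}
Let us recall the Euler-Jacobi formula (see e.g.\ \cite[Chap.~5]{G-H}). Let $g_1,\dots,g_n$ be polynomials in $n$ variables, of degrees $d_1,\dots,d_n$, whose homogenizations have no common zero at infinity and whose Jacobian determinant $J$ does not vanish on their common zero set $Z$. Then
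\begin{equation}\label{eq:EJ}
\sum_{p\in Z}\frac{G(p)}{J(p)}=0\qquad\text{whenever }\deg G\leq d_1+\cdots+d_n-n-1.
\end{equation}

We denote by $\iota(n,d)$ the number of $(k_0,\dots,k_r)\in\NN^n$ such that
\[
k_0\leq d-1,\qquad k_1,\dots,k_r\leq d-2,\qquad k_0+\cdots+k_r\leq m(d-2)-1.
\]

\begin{proposition}\label{prop:sigma}
We have $|Z|=d(d-1)^r$ and $|\sigma|\leq r\bigl(|Z|-2\iota(n,d)\bigr)$.
\end{proposition}

\begin{proof}
Let us first check that $F_1,\dots,F_r,F$ have no common zero on $\{x_0=0\}$. At such a point, the Euler relation would give $x_nF_n=0$. If $F_n=0$, the hyperplane $\{x_0=0\}$ is tangent to $X$. If $x_n=0$, the subspace $\{x_0=x_n=0\}$ is not transverse to $X$. Both cases are excluded by admissibility.

Let us set $f=F(1,y_1,\dots,y_n)$. The common zero set of $f_1,\dots,f_r,f$ is $Z$, and these zeros are simple by Lemma \ref{lem:hessian}. Hence $|Z|=d(d-1)^r$, and \eqref{eq:EJ} applies to any $G$ of degree at most
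\[
r(d-1)+d-n-1=n(d-2).
\]
Let $k=m(d-2)-1$ and let $\alpha,\beta$ be polynomials of degree at most $k$. Each entry of the matrix $\alpha\beta f_nH$ has degree at most
\[
2k+(d-1)+(d-2)=n(d-2)-1.
\]
It follows that $\sum_{p\in Z}\alpha(p)\beta(p)M_p=0$, where $M_p$ is the matrix of Lemma \ref{lem:hessian}. We can thus apply Lemma \ref{lem:iso} to the space $W$ of restrictions to $Z$ of the real polynomials of degree at most $k$. By Lemma \ref{lem:hessian}, the sum of signatures occurring there is $\sigma$.

It remains to compute $\dim W$. The ideal $(F_1,\dots,F_r,F)$ is a complete intersection, so it is saturated, and it defines a reduced scheme. It is therefore the homogeneous ideal of $Z$. As a consequence, $\dim W$ is the coefficient of $t^k$ in
\[
\frac{(1-t^d)(1-t^{d-1})^r}{(1-t)^{n+1}}=\frac{(1+t+\cdots+t^{d-1})(1+t+\cdots+t^{d-2})^r}{1-t},
\]
and this coefficient is $\iota(n,d)$.
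\end{proof}

\subsection{The number of components}
Counting lattice points in a dilated polytope gives $\iota(n,d)=v_nd^n+O(d^{n-1})$, and by inclusion-exclusion we have
\begin{equation}\label{eq:vn}
v_n=\frac1{n!}\sum_{j=0}^{m-1}(-1)^j\binom nj(m-j)^n.
\end{equation}
On the other hand, a smooth hypersurface of degree $d$ in $\CC\PP^q$ has total Betti number
\begin{equation}\label{eq:total}
\frac{(d-1)^{q+1}+(-1)^q}{d}+q-(-1)^q
\end{equation}
(see e.g.\ \cite{D-K}). By the Smith inequality, $b_*(\RR X_\infty)$ and $b_*(\RR X_\ax)$ are thus $O(d^{n-1})$. From Proposition \ref{prop:sigma} and \eqref{eq:morse1} we get:

\begin{theorem}\label{th:b0}
Let $n\geq4$ be even and let $X\subset\PP^n$ be a smooth real hypersurface of degree $d\geq2$. Then
\[
b_0(\RR X)\leq\frac{d(d-1)^{n-1}}2-\frac{n-1}{2(n-2)}\,\iota(n,d)+b_0(\RR X_\infty).
\]
In particular, $b_0(\RR X)\leq c_nd^n+O(d^{n-1})$, and $\zeta_{0,n}\leq c_n<1/2$.\qed
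\end{theorem}

The first values given by \eqref{eq:vn} are
\[
c_4=\frac{15}{32}<0.469,\qquad c_6=\frac{259}{576}<0.450,\qquad c_8=\frac{30019}{69120}<0.435.
\]
Let us set $w_n=1/2-v_n$. By symmetry of the cube, $w_n$ is the volume of the slab $m\leq t_1+\cdots+t_n\leq m+1$, which is $O(n^{-1/2})$ by the Berry-Esseen theorem. Hence
\[
c_n=\frac14+\frac{w_n}2-\frac{v_n}{2(n-2)}=\frac14+O(n^{-1/2}).
\]

\begin{example}[Threefolds]\label{ex:threefolds}
For $n=4$ we have $\iota(4,d)=\binom{d+1}4$, and the Smith inequality for the surface $X_\infty$ gives $2b_0(\RR X_\infty)\leq d^3-4d^2+6d$. Therefore,
\[
2b_0(\RR X)\leq d(d-1)^3-\frac32\binom{d+1}4+d^3-4d^2+6d.
\]
The right-hand side is smaller than $b_*(\CC X)=d^4-5d^3+10d^2-10d+8$ as soon as $d\geq47$.
\end{example}

\subsection{A Petrovsky inequality in odd dimension}
According to Griffiths' description of the Hodge numbers of a hypersurface, $h^{m,m+1}(\CC X)$ is the number of $(k_0,\dots,k_n)\in\{1,\dots,d-1\}^{n+1}$ with sum $(m+1)d$. It is thus equal to $w_nd^n+O(d^{n-1})$.

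\begin{theorem}\label{th:petrovsky}
Let $n=2m+2\geq4$ and let $X\subset\PP^n$ be a smooth real hypersurface of degree $d\geq2$. Then
\[
|\chi'(\RR X)|\leq2(n-1)\,h^{m,m+1}(\CC X)+\bigl(b_*(\CC X)-b_*(\RR X)\bigr)+O(d^{n-1}).
\]
\end{theorem}

\begin{proof}
By Proposition \ref{prop:sigma}, we can apply \eqref{eq:morse2} with $\iota=\iota(n,d)$. We have $|Z|=b_*(\CC X)+O(d^{n-1})$ by \eqref{eq:total}, and $|Z|-2\iota=2w_nd^n+O(d^{n-1})$. Lastly, $\varepsilon=O(d^{n-1})$.
\end{proof}

For a plane curve one would have $\chi'(\RR X)=2b_0(\RR X)$, and the statement would be Harnack's inequality, up to the error term. In large dimension, the theorem shows that many components cannot occur without much homology in odd degrees:

\begin{corollary}
Let us assume moreover that $b_i(\RR X)=0$ for every odd $i\leq m$, as is the case if all the components of $\RR X$ are spheres. Then
\[
b_0(\RR X)\leq\frac{1+2(n-1)w_n}{2n}\,d^n+O(d^{n-1}),
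\]
and the coefficient of $d^n$ is $O(n^{-1/2})$.
\end{corollary}

\begin{proof}
By Poincar\'e duality, $\chi'(\RR X)=2\sum_{i\leq m}(-1)^i(r-2i)b_i(\RR X)\geq2r\,b_0(\RR X)$ and $b_*(\RR X)\geq2b_0(\RR X)$. It is now enough to add these inequalities and to apply Theorem \ref{th:petrovsky}.
\end{proof}

\begin{remark}\label{rem:gap}
A gap remains between Theorem \ref{th:b0} and the constructions. For instance, the recursive bounds of \cite{Bihan}, combined with Brugall\'e's curves \cite{Brugalle}, give $\zeta_{0,4}\geq31/112$, while our upper bound is $15/32$. We also do not know whether $\zeta_{0,n}$ tends to $0$. Theorem \ref{th:petrovsky} alone cannot bring it below $1/4$, since it is compatible with $b_0=b_1=b_{r-1}=b_r\sim d^n/4$.
\end{remark}

\section{Hypersurfaces in a real projective manifold}\label{sec:general}
Let $Y$ be a smooth projective real variety of dimension $n=2m+2\geq4$ such that $\CC Y$ is connected. Let $L$ be an ample real line bundle on $Y$, and let us set $\lambda=(L^n)$. From now on, the constants implied in $O(d^{n-1})$ depend on $(Y,L)$ only.

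\begin{theorem}\label{th:general}
For any smooth hypersurface $X\subset Y$ defined by a real section of $L^{\otimes d}$, we have
\begin{gather*}
b_0(\RR X)\leq c_n\lambda\,d^n+O(d^{n-1}),\\
|\chi'(\RR X)|+b_*(\RR X)\leq\bigl(1+2(n-1)w_n\bigr)\lambda\,d^n+O(d^{n-1}).
\end{gather*}
\end{theorem}

In the absence of global coordinates, the critical set is no longer a complete intersection. We will replace it with a nearby one, which has only $O(d^{n-1})$ more points. By the Smith inequality, we can assume that $d$ is large.

\subsection{Choice of a projection}
Let us fix $\ell\geq1$ such that $L^{\otimes e}$ is very ample for all $e\geq\ell$. We set $A=L^{\otimes\ell}$ and we use $A$ to embed $Y$ in some $\PP^\nu$. Let $\tau$ be the section defining $X$.

We choose a general real pair $(x_0,x_n)$ of sections of $A$. It is admissible for $X$, and we keep the notation of \S\ref{subsec:pencil}. The hyperplanes tangent to $Y$ at some point of $X$ form a family of dimension at most $\nu-2$, which a general pencil avoids. Therefore, the differential of $x_n/x_0$ \emph{on $Y$} vanishes at no point of $Z$.

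The adjunction formula gives $\chi(\CC X)=(-1)^r\lambda d^n+O(d^{n-1})$, and shows that $\chi(\CC X_\infty)$ and $\chi(\CC X_\ax)$ are $O(d^{n-1})$. By the Lefschetz hyperplane theorem and Poincar\'e duality, these three varieties have bounded Betti numbers outside the middle degree. Using \eqref{eq:class} and the Smith inequality, we obtain
\begin{equation}\label{eq:estimates}
\begin{gathered}
|Z|=\lambda d^n+O(d^{n-1}),\qquad b_*(\CC X)=\lambda d^n+O(d^{n-1}),\\
b_*(\RR X_\infty)+b_*(\RR X_\ax)=O(d^{n-1}).
\end{gathered}
\end{equation}

Next, we choose general real sections $x_1,\dots,x_r$ of $A$. Then $\pi=(x_0:\cdots:x_n)$ is a finite morphism $Y\to\PP^n$ which is \'etale at each point of $Z$. Let $D$ be the divisor of $x_0$ and let $R$ be the ramification divisor of $\pi$. The functions $y_i=x_i/x_0$ are local coordinates on the open set $U=Y\moins(D\cup R)$, which contains $Z$, and
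\begin{equation}\label{eq:volume}
\dv(dy_1\wedge\cdots\wedge dy_n)=R-(n+1)D.
\end{equation}
In particular, the linear equivalence classes of $D$ and $R$ do not depend on $X$.

Lastly, let us write $d+e=q\ell$ with $\ell\leq e<2\ell$, and let $\tau'$ be a real section of $L^{\otimes e}$ which vanishes at no point of $Z$. The rational function $f=\tau\tau'/x_0^q$ is a local equation of $X$ near $Z$. We use the notation of \S\ref{subsec:hessian} for $f$ in the coordinates $y_i$.

\begin{lemma}\label{lem:poles}
The functions $f$, $f_i$ and $f_{ij}$ have their poles bounded by the divisor $\Delta=(q+2)D+3R$.
\end{lemma}

\begin{proof}
The vector field $\partial/\partial y_i$ is regular on $\PP^n$. By Cramer's rule, its lift to $Y$ has its poles bounded by $R$. Moreover, differentiation increases the order of a pole by at most one. As the poles of $f$ are bounded by $qD$, those of $f_i$ are bounded by $(q+1)D+R$, and those of $f_{ij}$ by $(q+2)D+3R$.
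\end{proof}

\subsection{A nearby complete intersection}
We regard the sections of $\cO_Y(\Delta)$ as rational functions. The class of $\Delta$ differs from that of $L^{\otimes d}$ by one of finitely many classes, so $\Delta$ is very ample for $d$ large. By Bertini's theorem and Lemma \ref{lem:poles}, there exist real sections $g_1,\dots,g_n$ of $\cO_Y(\Delta)$, as close as we wish to $f_1,\dots,f_r,f$, such that the divisors $D_i=\dv(g_i)+\Delta$ meet transversally along a finite set $\wt Z\subset U$. We have
\[
|\wt Z|=(\Delta^n)=\lambda d^n+O(d^{n-1}).
\]
Let $\wt J=\det(\partial g_i/\partial y_j)$ and, for $p\in\wt Z$, let us set $\wt M_p=(f_nH/\wt J)(p)$.

The points of $Z$ are simple common zeros of $f_1,\dots,f_r,f$. If the perturbation is small enough, each of them is close to exactly one point of $\wt Z$, by the implicit function theorem. We get in this way a subset $Z'\subset\wt Z$ and a bijection $Z\to Z'$ which commutes with conjugation. By continuity and Lemma \ref{lem:hessian}, the matrices $\wt M_p$ are invertible for $p\in Z'$, and
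\begin{equation}\label{eq:perturb}
\sum_{p\in Z',\ p=\ov p}\sgn\wt M_p=\sigma.
\end{equation}
Moreover, $|\wt Z\moins Z'|=O(d^{n-1})$ by \eqref{eq:estimates}.

Let us set $\Gamma=m\Delta-(m+2)D$, and let $\wt W\subset\RR[\wt Z]$ be the space of restrictions to $\wt Z$ of the real sections of $\cO_Y(\Gamma)$.

\begin{lemma}\label{lem:residue}
We have $\sum_{p\in\wt Z}\alpha(p)\beta(p)\wt M_p=0$ for all $\alpha,\beta\in\wt W$, and
\[
\dim\wt W=v_n\lambda d^n+O(d^{n-1}).
\]
\end{lemma}

\begin{proof}
Let $\alpha,\beta$ be sections of $\cO_Y(\Gamma)$ and let $G=\alpha\beta f_nf_{ij}$. By Lemma \ref{lem:poles}, $G$ is a section of $\cO_Y(2\Gamma+2\Delta)$, and $2\Gamma+2\Delta=n\Delta-(n+2)D$. Together with \eqref{eq:volume}, this shows that the form
\[
\omega=\frac{G\,dy_1\wedge\cdots\wedge dy_n}{g_1\cdots g_n}
\]
has its poles bounded by $D_1+\cdots+D_n$. The global residue theorem \cite[Chap.~5]{G-H} asserts that the residues of such a form at the points of $D_1\cap\cdots\cap D_n$ add up to zero. The residue at $p\in\wt Z$ is $G(p)/\wt J(p)$, hence the first assertion.

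For the second one, we use the Koszul resolution of $\cO_{\wt Z}(\Gamma)$. For $0\leq j\leq n$, its $j$-th term is the sum of $\binom nj$ copies of
\[
\cO_Y(\Gamma-j\Delta)=\cO_Y\bigl((m-j)\Delta-(m+2)D\bigr).
\]
By Kodaira vanishing and Serre duality, for $d$ large this line bundle only has cohomology in degree $0$ if $j<m$, and in degree $n$ if $j\geq m$. The hypercohomology spectral sequence thus has two rows, numbered $0$ and $n$, and $n+1$ columns, so that no differential joins the rows. It follows that the complex of global sections is a resolution of the image of $H^0(Y,\cO_Y(\Gamma))$ in $H^0(\wt Z,\cO_{\wt Z}(\Gamma))$. By the Riemann-Roch theorem,
\[
\dim\wt W=\sum_{j=0}^{m-1}(-1)^j\binom nj\chi\bigl(\cO_Y(\Gamma-j\Delta)\bigr)
=\frac{\lambda d^n}{n!}\sum_{j=0}^{m-1}(-1)^j\binom nj(m-j)^n+O(d^{n-1}),
\]
and we conclude with \eqref{eq:vn}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:general}]
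Let $W\subset\wt W$ be the subspace of functions which vanish on $\wt Z\moins Z'$, regarded as a subspace of $\RR[Z']$. Its codimension in $\wt W$ is $O(d^{n-1})$, so its dimension is $\iota=v_n\lambda d^n+O(d^{n-1})$. By Lemma \ref{lem:residue}, the assumptions of Lemma \ref{lem:iso} hold for $Z'$, the matrices $\wt M_p$ and $W$. Taking \eqref{eq:perturb} into account, we get $|\sigma|\leq r(|Z|-2\iota)$. Both inequalities now follow from Proposition \ref{prop:morse} and \eqref{eq:estimates}.
\end{proof}

Since $c_n<1/2$, Theorem \ref{th:general} and \eqref{eq:estimates} imply that the existence part of Harnack's theorem has no analogue in higher odd dimension:

\begin{corollary}
Given $(Y,L)$, there are only finitely many $d$ for which some smooth real hypersurface $X$ in the linear system of $L^{\otimes d}$ satisfies $2b_0(\RR X)=b_*(\CC X)$.\qed
\end{corollary}

\end{document}
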